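\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MGL}{\mathrm{MGL}}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title{Strong coniveau with finite coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the strong coniveau filtration with finite coefficients on every smooth projective complex variety: it is the image of a cohomology theory built from algebraic cobordism. We deduce that it specializes in families, and that coniveau $\geq c$ and strong coniveau $\geq c$ agree on $H^{2c+j}(X;\Z/p)$ whenever $\dim X-c\leq p^j$. The exponential order of this bound is optimal.
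\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex variety of dimension $n$ and let $A$ be an abelian group. The coniveau subgroup $N^cH^k(X;A)$ consists of the classes supported on a closed subset of codimension $\geq c$. The strong coniveau subgroup $\tilde N^cH^k(X;A)$ consists of the Gysin images $f_*\beta$, where $f\colon Y\to X$ is a morphism from a smooth projective variety of dimension $\leq n-c$. The second group lies in the first, and they are equal for $A=\mathbb{Q}$. Benoist and Ottem \cite{BO} found topological obstructions that separate them for $A=\Z$. They asked what happens with finite coefficients (see also Yagita \cite{Ya}), and whether strong coniveau specializes in families. Kameko \cite{Ka} showed that the two groups can differ on $H^3(X;\Z/2)$. Equality is known for some special varieties, for example in degree $2n-3$ on rationally connected ones (Voisin \cite{Vo}, Tian \cite{Ti}).

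The obstructions in these papers are necessary conditions for strong coniveau. Our goal is a necessary and sufficient condition for $A=\Z/m$. Let $K_j$ be the motivic space $U\mapsto \mathrm{Map}(U(\C),K(\Z/m,j))$, which represents $H^j(-;\Z/m)$ on smooth varieties. Let $\MGL$ be the algebraic cobordism spectrum and put
\[ E_j=\MGL\wedge (K_j)_+ .\]
The Betti realization of $E_j$ maps to $\Sigma^jH\Z/m$ by the product of the Thom class and the tautological class. This gives a natural map
\[ \Theta\colon E_j^{a,b}(X)\to H^{a+j}(X;\Z/m). \]
Our main result is the following.

\begin{theorem}\label{thm:main}
For all $m\geq 1$, $j\geq 0$ and $0\leq c\leq n$,
\[ \tilde N^cH^{2c+j}(X;\Z/m)=\Theta\bigl(E_j^{2c,c}(X)\bigr). \]
\end{theorem}

Thus every obstruction to strong coniveau with finite coefficients comes from stable motivic homotopy theory. As a first application, we answer the specialization question for these coefficients.

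\begin{theorem}\label{thm:spec}
Let $\mathcal X\to T$ be a smooth projective family over a smooth connected curve and let $\alpha\in H^k(\mathcal X;\Z/m)$. If $\alpha|_{\mathcal X_t}$ has strong coniveau $\geq c$ for uncountably many $t\in T$, then it has strong coniveau $\geq c$ for all $t\in T$.
\end{theorem}

Next, we show that the obstructions vanish in a large range.

\begin{theorem}\label{thm:range}
Let $j\geq1$ and $0\leq c\leq n$. Suppose that
\begin{itemize}
\item[(1)] $m=p$ is prime and $n-c\leq p^j$, or
\item[(2)] $n-c\leq p$ for every prime $p$ dividing $m$.
\end{itemize}
Then $\tilde N^cH^{2c+j}(X;\Z/m)=N^cH^{2c+j}(X;\Z/m)$. More precisely, every class in the latter group is of the form $f_*(x_1\cdots x_j)$, where $f\colon Y\to X$ is a morphism, $Y$ is smooth projective of pure dimension $n-c$, and $x_1,\dots,x_j\in H^1(Y;\Z/m)$.
\end{theorem}

So, with $\Z/p$ coefficients, the two groups can differ only in degrees $2c<k<2c+\log_p(n-c)$, and the two filtrations coincide if $p\geq n-1$. For $c=0$, the last assertion is a global form of the norm residue theorem in which all the symbols are unramified. The bound in (1) has the right order of growth in $j$.

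\begin{theorem}\label{thm:ex}
For every prime $p$ and every $j\geq 1$, there is a smooth projective complex variety $X$ of dimension $4p^{j+2}$ with $\tilde N^1H^{j+2}(X;\Z/p)\neq N^1H^{j+2}(X;\Z/p)$.
\end{theorem}

To prove Theorem~\ref{thm:main}, we have to produce smooth projective varieties from a bordism class of an open variety. We first move the class off the boundary on Jouanolou's affine bundle \cite{Jo}. This uses the quadric models of spheres of Asok, Doran and Fasel \cite{ADF}, the representability theorem of Asok, Hoyois and Wendt \cite{AHW}, and a rescaling argument in the style of Quillen \cite{Qu}. We then return to the projective variety along a rational section of the affine bundle. Its poles are small except where the equations of the boundary are $N$-th powers. The recursion that defines this section was suggested by the use of anisotropic forms in valuation theory. Theorem~\ref{thm:range} also uses a motivic form of the Conner--Floyd relations \cite{CF} for the toral class of $(B\Z/p)^j$. Theorem~\ref{thm:ex} extends the argument with Milnor operations in \cite{Ka}.

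Finite coefficients are needed because taking roots of the boundary equations kills the ramification of a class modulo $m$, but not that of an integral class. We make no claim for $A=\Z$.

Section~\ref{sec2} proves a homotopy extension property for quadric bundles. In Section~\ref{sec3}, we represent bordism classes by smooth projective varieties. We prove Theorems~\ref{thm:main} and \ref{thm:spec} in Section~\ref{sec4}, Theorem~\ref{thm:range} in Section~\ref{sec5}, and Theorem~\ref{thm:ex} in Section~\ref{sec6}.

Varieties are quasi-projective over $\C$ and may be disconnected. A normal crossing divisor $D=D_1+\dots+D_r$ is a union of smooth divisors that meet transversally; they may be empty or disconnected. We put $D_I=\bigcap_{l\in I}D_l$. Groups with one index are singular (co)homology groups, and groups with two indices are motivic. We use the six operations, duality and Gysin maps as in \cite{CD,De}. For $\gamma\in\MGL_{2d,d}(U)$, we write $[\gamma]$ for its image in $H_{2d}(U;\Z)$.

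\section{Sections of quadric bundles}\label{sec2}

In this section, we recall the homotopy invariance of torsors. We use it to extend homotopies from a normal crossing divisor, first for orthogonal groups and then for quadrics.

\subsection{Homotopy invariance of torsors}
Let $V$ be a smooth affine variety. We call a group scheme $G$ over $V$ \emph{admissible} if it is the special orthogonal group of a Zariski locally split quadratic bundle of rank $\geq 5$. By \cite[Theorem 3.3.7]{AHW}, a Nisnevich locally trivial torsor on $V\times\A^q$ under a split special orthogonal group is pulled back from $V$. An admissible group is a twist of a split one by a Zariski locally trivial torsor, so the same holds for it. In particular:
\begin{itemize}
\item[(H)] Every section over $V\times 0$ of a Nisnevich locally trivial $G$-torsor on $V\times \A^q$ extends to $V\times\A^q$.
\end{itemize}
For a $V$-scheme $T$, we call a section of $G$ over $T\times\A^q$ \emph{normalized} if it equals $1$ on $T\times 0$.

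\subsection{Extension from a normal crossing divisor}

\begin{proposition}\label{prop:G}
Let $G$ be admissible and let $B=B_1+\dots+B_r$ be a normal crossing divisor in $V$. Every normalized section $g$ of $G$ over $B\times\A^q$ extends to a normalized section over $V\times\A^q$.
\end{proposition}

\begin{proof}
We use induction on $r$, for all $q$ at once. The case $r=0$ is trivial. Put $B'=B_1+\dots+B_{r-1}$. By induction, we may assume that $g=1$ over $B'$.

First we extend $g$ to an \'etale neighborhood of $B_r$. Let $t_l$ be the canonical section of $\OO(B_l)$. Consider the affine scheme of tuples $(x,y,\phi_1,\dots,\phi_{r-1})$, where $x\in V$, $y\in B_r$, and $\phi_l\colon \OO(B_l)|_y\to\OO(B_l)|_x$ is an isomorphism taking $t_l(y)$ to $t_l(x)$. It is smooth over $V$ by transversality, and it has the section $(x,x,1,\dots,1)$ over $B_r$. By \cite[Tag 07M7]{St}, this section extends over an affine \'etale $V$-scheme $N$ such that $N\to V$ is an isomorphism over $B_r$. We obtain a retraction $N\to B_r$ that maps the preimage of $B'$ into $B'\cap B_r$. Pulling back $g|_{B_r}$ gives a normalized section $\tilde g$ over $N\times\A^q$, which agrees with $g$ over the preimage of $B$.

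Let $V^\circ=V-B_r$ and $N^\circ=N-B_r$. Choose generators $f_1,\dots,f_s$ of the ideal of $B_r$, and functions $u_i$ on the affine variety $V^\circ$ with $\sum u_if_i=1$. For $\lambda_1,\dots,\lambda_s\in\A^q$, put
\[ k(\lambda_1,\dots,\lambda_s)=\tilde g(u_1\lambda_1+\dots+u_s\lambda_s). \]
This is a normalized section over $N^\circ\times\A^{qs}$. Use it to glue the trivial torsors on $V^\circ\times\A^{qs}$ and $N\times\A^{qs}$. By (H), we can write $k=k'k''$ with normalized sections $k'$ over $V^\circ\times\A^{qs}$ and $k''$ over $N\times\A^{qs}$. Since $k=1$ over $B'$, the sections $k'$ and $(k'')^{-1}$ glue to a normalized section $h$ over $B'\times\A^{qs}$. Extend $h$ by induction and replace $(k',k'')$ by $(k'h^{-1},hk'')$. Then $k'$ and $k''$ both equal $1$ over $B'$.

Now substitute $\lambda_i=f_i\lambda$. We get $\tilde g=g'g''$, where $g''=1$ over $B'$. We also have $g''=1$ over $B_r$, because $k''$ is normalized. The sections $g'$ over $V^\circ\times\A^q$ and $\tilde g(g'')^{-1}$ over $N\times\A^q$ glue to the required extension.
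\end{proof}

\subsection{Quadric bundles}\label{ss:quadric}
Let $\xi$ be a vector bundle of rank $e\geq3$ on $V$. Put
\[ Q=\{(v,\phi,z)\in\xi\oplus\xi^\vee\oplus\OO \mid \phi(v)+z^2=1\},\qquad \Lambda=\{v=0,\ z=-1\}\subset Q. \]
We point $Q$ by the section $\infty=(0,0,1)$. The subscheme $\Lambda$ is a vector bundle over $V$, and its normal bundle is $\xi$. By \cite[Theorem 3.1.1]{ADF}, $Q-\Lambda$ is $\A^1$-contractible over $V$. Hence $Q\to Q/(Q-\Lambda)$ identifies $Q$ with the Thom sphere $S^\xi$ in the pointed motivic homotopy category over $V$, compatibly with base change.

The admissible group $G=SO(\xi\oplus\xi^\vee\oplus\OO)$ acts on $Q$. By Witt's theorem over local rings, any two sections of $Q$ lie Zariski locally in the same orbit. So the stabilizer $H$ of a section is admissible, $Q=G/H$, and $G\to Q$ is Zariski locally split. For a $V$-scheme $T$, let $\Sing Q(T)$ be the simplicial set of sections of $Q$ over $T\times\Delta^\bullet$, where $\Delta^\bullet$ denotes the algebraic simplices. Since torsors under $G$ and $H$ are homotopy invariant, \cite[Theorem 2.4.2]{AHW} shows that $\Sing Q(V)$ is the space of motivic sections of $S^\xi$ over $V$.

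\begin{proposition}\label{prop:Kan}
For every normal crossing divisor $B\subset V$, the restriction map $\Sing Q(V)\to\Sing Q(B)$ is a Kan fibration.
\end{proposition}

\begin{proof}
Let $\sigma_0$ be a section of $Q$ over $V$, and let $\sigma$ be a section over $B\times\A^1$ that equals $\sigma_0$ on $B\times0$. We claim that $\sigma=g\sigma_0$ over $B\times\A^1$ for a normalized section $g$ of $G$ over $V\times\A^1$. In particular, $\sigma|_{B\times1}$ extends to $V$.

Write $B=B'+B_r$ as before. By induction on $r$, we may assume that $\sigma=\sigma_0$ over $B'$. Let $H$ be the stabilizer of $\sigma_0$. Over $B_r\times\A^1$, the elements of $G$ taking $\sigma_0$ to $\sigma$ form a Zariski locally trivial $H$-torsor. By (H), it has a normalized section $g_r$. Over $B'\cap B_r$, this section lies in $H$. By Proposition~\ref{prop:G} for $H$ on $B_r$, we may arrange that $g_r=1$ there. Then $g_r$ and $1$ glue over $B\times\A^1$, and Proposition~\ref{prop:G} for $G$ proves the claim.

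An algebraic horn in $\Delta^q\cong\A^q$ is the union of the coordinate hyperplanes. So a lifting problem is a section $\tau$ of $Q$ over the normal crossing divisor
\[ C=(V\times\{x_1\cdots x_q=0\})\cup(B\times\A^q)\subset V\times\A^q. \]
The section $\tau(y,\lambda x)$ over $C\times\A^1$ equals $\tau$ at $\lambda=1$. At $\lambda=0$ it equals $\tau(y,0)$, which extends to $V\times\A^q$. By the claim for $C\subset V\times\A^q$, the section $\tau$ extends.
\end{proof}

\section{Bordism classes of open varieties}\label{sec3}

In this section, we first recall how supports give rise to projective varieties. Next, we move a bordism class off the boundary on an affine bundle. Then we construct a section of that bundle with small poles and combine the two steps.

\subsection{Classes with supports}\label{ss:supports}
Let $D$ and $Z$ be disjoint closed subsets of a smooth variety $S$. There is an exact sequence
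\begin{equation}\label{eq:supp}
\MGL^{2e,e}_Z(S)\to\MGL^{2e,e}(S,D)\to\MGL^{2e,e}(S-Z,D).
\end{equation}
We say that a class in the middle group is \emph{supported on $Z$} if it comes from the first group.

Suppose that $S$ is projective of dimension $d+e$. Duality gives
\[ \MGL^{2e,e}(S,D)\cong\MGL_{2d,d}(S-D), \]
compatibly with shrinking $D$. We identify these two groups. By Levine's theorem \cite[Theorem 3.1]{Le}, which is unconditional by \cite{Ho}, the group $\MGL_Z^{2e,e}(S)$ is generated by the classes of morphisms $Y\to Z$ with $Y$ smooth projective of dimension $d$. Hence a class in $\MGL_{2d,d}(S-D)$ that is supported on $Z$ is an integral combination of images of fundamental classes of such varieties $Y$.

\subsection{Moving a class on an affine bundle}

\begin{proposition}\label{prop:affine}
Let $U$ be the complement of a normal crossing divisor in a connected smooth projective variety $\bar U$, and let $\gamma\in\MGL_{2d,d}(U)$. There are a connected smooth projective variety $P$ and a lift $\gamma'\in\MGL_{2d,d}(U\times P)$ of $\gamma$ with the following property. Put $W=\bar U\times P$, $D=(\bar U-U)\times P$ and $e=\dim W-d$. For every affine space bundle $J\to W$ with $J$ affine, the pull-back of $\gamma'$ to $\MGL^{2e,e}(J,D_J)$ is supported on a closed subset disjoint from the preimage $D_J$ of $D$.
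\end{proposition}

\begin{proof}
The spectrum $\MGL$ is a filtered colimit of Thom spectra over Grassmannians. So $\gamma$ comes from a stable map
\begin{equation}\label{eq:stable}
S^{2(d+s),d+s}\to \mathrm{Th}_{U\times \mathrm{Gr}}(\eta),
\end{equation}
where $\eta$ is the tautological bundle, of rank $s$, on a Grassmannian $\mathrm{Gr}$. By the Thom isomorphism, the Hurewicz image of \eqref{eq:stable} is a lift $\gamma_1\in\MGL_{2d,d}(U\times\mathrm{Gr})$ of $\gamma$.

For the moment, let $W=\bar U\times\mathrm{Gr}$, with boundary $D$, structure map $\pi$ and tangent bundle $T$. The extension by zero of the unit from $W-D$ is the total fiber of the cube of pushforwards of the units of the strata $D_I$. Since $\pi_\sharp\simeq\pi_*\Sigma^T$, the map \eqref{eq:stable} is a point in the total fiber of the cube
\[ I\mapsto\{\text{stable maps }(\PP^1)^{\wedge(d+s)}\to S^{T\oplus\eta}\text{ over }D_I\}. \]
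Finite limits commute with filtered colimits. So this point comes from the cube of unstable pointed maps $(\PP^1)^{\wedge q}\to S^\xi$, where $q$ is large and $\xi=T\oplus\eta\oplus\OO^{q-d-s}$.

Now put $P=\mathrm{Gr}\times(\PP^1)^q$, and let $W$ and $D$ be as in the statement. Then $\xi$ has rank $e$. Composing with $(\PP^1)^q_+\to(\PP^1)^{\wedge q}$ gives a point $\sigma$ in the total fiber of the cube
\[ I\mapsto\{\text{motivic sections of }S^\xi\text{ over }D_I\}. \]
Let $\gamma'$ be the external product of $\gamma_1$ with the class of a point of $(\PP^1)^q$. It lifts $\gamma$. Up to sign, it is the pull-back of the Thom class of $\xi$ by $\sigma$.

Pull $\sigma$ back to $J$. By Subsection~\ref{ss:quadric}, the cube becomes $I\mapsto\Sing Q(J\times_WD_I)$. All its matching maps are fibrations by Proposition~\ref{prop:Kan}. So its total homotopy fiber is the fiber of $\Sing Q(J)\to\Sing Q(D_J)$ over $\infty$. Hence $\sigma$ is represented by a section $J\to Q$ that equals $\infty$ on $D_J$. The Thom class on $Q$ is supported on $\Lambda$, which does not meet $\infty$. Therefore the pull-back of $\gamma'$ is supported on $\sigma^{-1}(\Lambda)$, which does not meet $D_J$.
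\end{proof}

\subsection{A section with small poles}\label{ss:poles}
Let $W$ be a connected smooth projective variety with a normal crossing divisor $D=D_1+\dots+D_r$. Let $t_l$ be the canonical section of $\OO(D_l)$ and put $t=t_1\cdots t_r$. Choose a very ample line bundle $H$ such that every $H(-D_l)$ is globally generated, and let $(h_\nu)$ be a basis of $H^0(W,H)$. Jouanolou's bundle
\[ J=\Bigl\{(a_\nu)\in\bigoplus\nolimits_\nu H^{-1}\Bigm| \sum\nolimits_\nu a_\nu h_\nu=1\Bigr\} \]
is an affine variety. It is a torsor over $W$ under the vector bundle $\mathcal E$ defined by $\sum a_\nu h_\nu=0$. We write $v_E$ for the order of a rational section of a line bundle along a prime divisor $E$.

\begin{proposition}\label{prop:poles}
Let $M\geq1$ and $\varepsilon>0$. There are a smooth projective variety $S$, a birational morphism $\pi\colon S\to W$ that is an isomorphism over $W-D$, a closed subset $\Gamma\subset S$, and a section $(a_\nu)$ of $J$ over $(W-D)-\Gamma$, such that every component $E$ of $\pi^{-1}(D)$ satisfies the following{\rm :}
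\begin{itemize}
\item[(1)] If $E$ meets $\Gamma$, then $M$ divides $v_E(t_l)$ for all $l$.
\item[(2)] If $E$ is not contained in $\Gamma$, then $v_E(a_\nu)\geq-\varepsilon v_E(t)$ for all $\nu$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $k=r(\dim W+2)$. Divide $\{1,\dots,k\}$ into $r$ consecutive blocks of length $\dim W+2$, and let $l(i)$ be the number of the block containing $i$. Choose a multiple $N\geq2$ of $M$ with $k/N\leq\varepsilon$. Put $H_0=H$ and $H_i=H_{i-1}^{\otimes N}(-D_{l(i)})$. By induction, $H_i\otimes H^{-1}$ is globally generated. Choose general sections $g_{i\nu}$ of $H_i\otimes H^{-1}$ and put $g_i=\sum_\nu g_{i\nu}h_\nu$. Then the first $\dim W+1$ sections $g_i$ of each block have no common zero.

Define rational sections $y_i$ of $H_i$ and $b_{i\nu}$ of $H_i\otimes H^{-1}$ by $y_0=0$, $b_{0\nu}=0$ and
\begin{equation}\label{eq:rec}
y_i=\frac{y_{i-1}^N}{t_{l(i)}}+g_i,\qquad b_{i\nu}=\frac{y_{i-1}^{N-1}\,b_{i-1,\nu}}{t_{l(i)}}+g_{i\nu}.
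\end{equation}
They are regular on $W-D$, and $\sum_\nu b_{i\nu}h_\nu=y_i$. Choose $S$ so that $y_k$ extends to a morphism from $S$ to the $\PP^1$-bundle compactifying $H_k$. Let $\Gamma$ be the preimage of the zero section, and put $a_\nu=b_{k\nu}/y_k$ on $(W-D)-\Gamma$.

(1) Let $x\in E\cap\Gamma$. We have
\begin{equation}\label{eq:power}
y_{i-1}^N=t_{l(i)}(y_i-g_i).
\end{equation}
The section $y_k$ is regular at $x$ and $S$ is normal. So every $y_i$ is regular at $x$, by descending induction. If $t_l(x)\neq0$, then $v_E(t_l)=0$. Suppose that $t_l(x)=0$. By \eqref{eq:power}, $y_i(x)=0$ for the first $\dim W+1$ indices $i$ of the $l$-th block. For one of these indices, $g_i(x)\neq0$, so $y_i-g_i$ is invertible at $x$. By \eqref{eq:power} again, $t_l$ is a unit times an $N$-th power at $x$. Hence $N$ divides $v_E(t_l)$.

(2) Write $v=v_E$ and $\delta=v(t)$. We show by induction on $i$ that
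\begin{equation}\label{eq:est}
v(b_{i\nu})\geq\min(0,v(y_i))-i\delta/N.
\end{equation}
This is clear if $i=0$ or $y_{i-1}=0$. Otherwise, put $\mu=v(y_{i-1})$ and $w=N\mu-v(t_{l(i)})$. Since $g_i$ is regular, $\min(0,v(y_i))=\min(0,w)$. Since $N\mu\leq w+\delta$, we have $\max(0,\mu)\leq\max(0,w)+\delta/N$. So the first summand of $b_{i\nu}$ in \eqref{eq:rec} has order at least
\begin{align*}
w-\mu+\min(0,\mu)-(i-1)\delta/N&=w-\max(0,\mu)-(i-1)\delta/N\\
&\geq\min(0,w)-i\delta/N.
\end{align*}
The second summand is regular, and \eqref{eq:est} follows. If $E\not\subset\Gamma$, then $v(y_k)\leq0$. Hence $v(a_\nu)\geq-k\delta/N\geq-\varepsilon\delta$.
\end{proof}

\subsection{Representation by projective varieties}

\begin{proposition}\label{prop:rep}
Let $W$, $D$ and $\gamma'$ be as in Proposition~\ref{prop:affine}, and let $M\geq1$. There are a smooth variety $V$ and a birational morphism $V\to W$, which is an isomorphism over $W-D$, such that{\rm :}
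\begin{itemize}
\item[(1)] The pull-back of each divisor $D_l$ to $V$ is divisible by $M$.
\item[(2)] The image of $\gamma'$ in $\MGL_{2d,d}(V)$ is an integral combination of classes of morphisms $Y\to V$ with $Y$ smooth projective of dimension $d$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $J$ as in Subsection~\ref{ss:poles}. By Proposition~\ref{prop:affine}, the pull-back of $\gamma'$ to $J$ is supported on a closed subset disjoint from $D_J$. As $J$ is affine, we may enlarge this subset to $\{F=1\}$, where $F$ is a regular function vanishing on $D_J$. Locally on $W$, the function $F$ is $t$ times a polynomial in the coordinates $a_\nu$. Let $\kappa\geq1$ bound the degrees of these polynomials on a finite open cover. Apply Proposition~\ref{prop:poles} with $\varepsilon<1/\kappa$.

Put $S_0=S-\Gamma$. We write $D$ also for its preimages. Consider the effective divisor
\[ R=\sum\nolimits_E\lfloor\varepsilon v_E(t)\rfloor E \]
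on $S_0$, where $E$ runs over the components of $D$. Let $J_0=J\times_WS_0$, and let $J'$ be the torsor over $S_0$ obtained from $J_0$ by the map $\mathcal E\to\mathcal E(R)$. Its sections are the solutions of $\sum a_\nu h_\nu=1$ with poles bounded by $R$. The natural map $J_0\to J'$ is an isomorphism outside $D$. By Proposition~\ref{prop:poles} (2), the section $(a_\nu)$ extends to a section $a\colon S_0\to J'$.

If $\rho$ is a local equation of $R$, the functions $\rho a_\nu$ are regular on $J'$. So, locally, $F$ is $t\rho^{-\kappa}$ times a regular function on $J'$. Since $\kappa\varepsilon<1$, the function $F$ is regular on $J'$ and vanishes over $D$. Thus the equation $F=1$ defines closed subsets of $J_0$ and of $J'$, both disjoint from $D$, which we may identify. Call this subset $Z$. In the commutative square
\[ \begin{array}{ccc}
\MGL_Z^{2e,e}(J')&\longrightarrow&\MGL^{2e,e}(J',D)\\
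\downarrow&&\downarrow\\
\MGL_Z^{2e,e}(J_0)&\longrightarrow&\MGL^{2e,e}(J_0,D)
\end{array} \]
the left map is an isomorphism by excision. The right map is an isomorphism because both groups equal $\MGL^{2e,e}(S_0,D)$ by homotopy invariance. Hence the pull-back of $\gamma'$ to $J'$ is supported on $Z$. Restricting along $a$, we find that the pull-back of $\gamma'$ to $(S_0,D)$ is supported on $a^{-1}(Z)$.

The set $Z'=\Gamma\cup a^{-1}(Z)$ is closed in $S$, and $\gamma'$ vanishes in $\MGL^{2e,e}(S-Z',D-Z')$. Let $B$ be the union of the components of $D\subset S$ that do not meet $\Gamma$, and put $V=S-B$. Assertion (1) follows from Proposition~\ref{prop:poles} (1). The set $B$ is disjoint from $Z'$. By \eqref{eq:supp}, the image of $\gamma'$ in $\MGL^{2e,e}(S,B)=\MGL_{2d,d}(V)$ is supported on $Z'$. Assertion (2) follows from Subsection~\ref{ss:supports}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:spec}}\label{sec4}

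In this section, we first extend classes with finite coefficients across the boundary. Next, we approximate $K_j$ by smooth varieties. Then we prove the two theorems.

\subsection{Root stacks}\label{ss:root}
Let $U$ be the complement of a normal crossing divisor $\sum D_l$ in a smooth projective variety $\bar U$. Let $\mathcal U_M\to\bar U$ be the stack obtained by taking an $M$-th root of every $D_l$. It is a smooth Deligne--Mumford stack containing $U$. We have
\begin{equation}\label{eq:root}
\varinjlim\nolimits_M H^*(\mathcal U_M;\Z/m)=H^*(U;\Z/m).
\end{equation}
To see this, compare the higher direct images on $\bar U$. At a point lying on exactly $s$ of the divisors, the map on stalks is the isomorphism $\varinjlim_M H^*((\Z/M)^s;\Z/m)\to H^*(\Z^s;\Z/m)$.

\begin{proposition}\label{prop:push}
Let $f\colon U\to X$ be a morphism from a smooth variety to a projective variety. Let $\gamma\in\MGL_{2d,d}(U)$ and $\beta_i\in H^{j_i}(U;\Z/m)$ for $1\leq i\leq s$, where $s\geq1$. There are a smooth projective variety $Y$ of pure dimension $d$, a morphism $g\colon Y\to X$ and classes $\beta_i'\in H^{j_i}(Y;\Z/m)$ such that
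\[ f_*(\beta_1\cdots\beta_s\cap[\gamma])=g_*(\beta'_1\cdots\beta'_s\cap[Y]). \]
\end{proposition}

\begin{proof}
We may assume that $U$ is connected. Choose $\bar U$ so that $f$ extends to it. By \eqref{eq:root}, all the $\beta_i$ extend to $\mathcal U_M$ for some $M$. Take $\gamma'$ and $V\supset U\times P$ as in Propositions~\ref{prop:affine} and \ref{prop:rep}. By Proposition~\ref{prop:rep} (1), the map $V\to\bar U$ lifts to $\mathcal U_M$. So the pull-backs of $f$ and of the $\beta_i$ to $U\times P$ extend to $V$, and the left-hand side can be computed on $V$. There $[\gamma']$ is an integral combination of classes of smooth projective varieties of dimension $d$. Let $Y$ be their disjoint union, pull back the $\beta_i$, and absorb the coefficients into $\beta_1'$.
\end{proof}

\subsection{Approximation by smooth varieties}
We work in the $\infty$-category of presheaves of spaces on smooth affine varieties. Let $\mathcal F\mapsto|\mathcal F|$ be the colimit-preserving extension of $U\mapsto U(\C)$. For an affine variety $C$, possibly singular, let $\Sing C$ be the presheaf $U\mapsto\mathrm{Hom}(U\times\Delta^\bullet,C)$. There is a natural map $|\Sing C|\to C(\C)$. We call a presheaf \emph{finite} if it is built from $\emptyset$ by finitely many pushouts along maps $U_0\times S^{q-1}\to U_0$, with $U_0$ smooth affine and $q\geq0$. Every presheaf is a filtered colimit of finite ones.

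\begin{proposition}\label{prop:approx}
Let $\mathcal F$ be finite and let $b\in H^j(|\mathcal F|;\Z/m)$. There are a smooth affine variety $U$, a map $\mathcal F\to\Sing U$ and a class $\beta\in H^j(U;\Z/m)$ that pulls back to $b$.
\end{proposition}

\begin{proof}
We use induction on the number of pushouts. Let $\mathcal F$ be obtained from $\mathcal F'$ by a map $U_0\times S^{q-1}\to\mathcal F'$, and let $(U',\beta')$ be a solution for $\mathcal F'$. The resulting map $S^{q-1}\to(\Sing U')(U_0)$ is represented by a simplicial map on a subdivision of the sphere. That is, it is represented by a morphism $\phi\colon U_0\times\Sigma\to U'$, where $\Sigma$ is a union of faces of an algebraic simplex $\Delta^s$ and $\Sigma(\C)\simeq S^{q-1}$. After multiplying $U'$ by an affine space, we may assume that $\phi$ is a closed immersion.

Let $C$ be the affine variety obtained by gluing $U'$ and $U_0\times\Delta^s$ along $U_0\times\Sigma$. The map $\mathcal F'\to\Sing U'$ extends to a map $\mathcal F\to\Sing C$, and $C(\C)$ is the homotopy pushout of $|\mathcal F|\leftarrow|\mathcal F'|\to U'(\C)$. So $b$ and $\beta'$ come from a class on $C$. Embed $C$ in an affine space. By Gabber's theorem \cite{Ga}, $C$ has the same \'etale cohomology with finite coefficients as its henselization in that space. Hence the class extends to an affine \'etale neighborhood $U$ of $C$.
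\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Put $d=n-c$. A class of strong coniveau $\geq c$ can be written as $f_*\beta$ with $f\colon Y\to X$ and $Y$ of pure dimension $d$, because components of smaller dimension may be multiplied by projective spaces. The class $\beta\in H^j(Y;\Z/m)$ is a map $Y\to K_j$, so it defines an element of $E_j^{0,0}(Y)$. The Gysin image of this element in $E_j^{2c,c}(X)$ is sent by $\Theta$ to $f_*\beta$.

Conversely, take an element of $E_j^{2c,c}(X)$. By compactness, it comes from $(\MGL\wedge\mathcal F_+)^{2c,c}(X)$ for a finite presheaf $\mathcal F$ with a map to $K_j$. Apply Proposition~\ref{prop:approx} to the tautological class on $|\mathcal F|$. Since $U\to\Sing U$ is a motivic equivalence, we obtain an element
\[ \gamma\in(\MGL\wedge U_+)^{2c,c}(X)\cong\MGL_{2d,d}(X\times U). \]
The image of the given element under $\Theta$ is Poincar\'e dual to $\pm(\mathrm{pr}_X)_*(\beta\cap[\gamma])$. By Proposition~\ref{prop:push}, it has strong coniveau $\geq c$.
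\end{proof}

\subsection{Proof of Theorem~\ref{thm:spec}}

\begin{proof}
We may assume that $k=2c+j$ with $j\geq0$. The morphisms $Y\to\mathcal X_t$ with $Y$ smooth projective of pure dimension $\dim\mathcal X_t-c$ form countably many irreducible algebraic families. One of these families dominates $T$ and has a member for which $\alpha|_{\mathcal X_t}=f_*\beta$ for some class $\beta$. Choose a curve through this member that dominates $T$, and pass to a cover on which $\beta$ is invariant under monodromy. After replacing $T$ by a finite cover, we obtain a dense affine open set $T^\circ\subset T$, a smooth projective family $\mathcal Y\to T^\circ$ and a $T^\circ$-morphism $f\colon\mathcal Y\to\mathcal X^\circ=\mathcal X|_{T^\circ}$. Since $T^\circ$ has the homotopy type of a graph, $\beta$ extends to $\mathcal Y$. Then $f_*\beta$ and $\alpha$ agree on all fibers over $T^\circ$. As in the previous proof, $f_*\beta=\Theta(\gamma)$ for some $\gamma\in E_j^{2c,c}(\mathcal X^\circ)$.

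Let $0\in T-T^\circ$. Shrink $T$ so that $T^\circ=T-\{0\}$ and a local parameter $z$ at $0$ is invertible on $T^\circ$. Multiply $\gamma$ by the class of $z$, which has bidegree $(1,1)$, and take the residue along $\mathcal X_0$. This gives an element $\gamma_0\in E_j^{2c,c}(\mathcal X_0)$. Both operations commute with $\Theta$ up to sign. The family $\mathcal X$ is topologically a product over a small disk around $0$. So, in singular cohomology, their composite is restriction to a nearby fiber, up to sign. Hence $\Theta(\gamma_0)=\pm\alpha|_{\mathcal X_0}$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:range}}\label{sec5}

In this section, we lift a class of coniveau $\geq c$ to a quotient of $\MGL$. We then map this quotient to the bordism of a product of lens spaces. By the Chinese remainder theorem, we may assume that $m$ is a power of a prime $p$. We assume that $X$ is connected and put $d=n-c$.

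\subsection{Quotients of algebraic cobordism}
Let $\LL=\pi_{2*,*}\MGL$ be the Lazard ring, and let $[p](y)=\sum_{i\geq0}a_iy^{i+1}$ be the $p$-series. For $l\geq1$, the coefficient $a_{p^l-1}$ is a polynomial generator of $\LL_{(p)}$. So we can choose polynomial generators $u_1,u_2,\dots$ of $\LL$ such that $v_l:=u_{p^l-1}$ is a unit multiple of $a_{p^l-1}$ modulo $p$. For $i<p^l-1$, the coefficient $a_i$ lies in the ideal $I_l=(p,v_1,\dots,v_{l-1})$. Put $v_0=m$ and define $\MGL$-modules
\[ P(0)=\MGL_{(p)}/(u_i\mid i+1\text{ is not a power of }p),\qquad P(l+1)=P(l)/v_l. \]
We use the following facts, where $U$ is a smooth variety.
\begin{itemize}
\item[(a)] The colimit of the $P(l)$ represents motivic cohomology with $\Z/m$ coefficients. This is the Hopkins--Morel--Hoyois theorem \cite{Ho}.
\item[(b)] $P(l)_{a,b}(U)=0$ for $a<b$, by Morel's connectivity theorem \cite{Mo}.
\item[(c)] The map $\MGL_{*,*}(U)_{(p)}\to P(0)_{*,*}(U)$ is surjective.
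\end{itemize}
For (c), recall from \cite{NSO} that $\MGL_{*,*}(U)$ is a comodule over the Hopf algebroid of complex cobordism. By Quillen's splitting, its $p$-localization is extended from $BP_*$. The ring $\LL_{(p)}$ is polynomial over $BP_*$ on the $u_i$ that occur in the definition of $P(0)$. So these $u_i$ act as a regular sequence, which gives (c).

\begin{proposition}\label{prop:zero}
If $m=p$ and $l\geq1$, every homogeneous element of $I_l$ acts as zero on $P(l)$.
\end{proposition}

\begin{proof}
The mod $p$ motivic cohomology of $\C$ is $\Z/p[\tau]$, with $\tau$ in bidegree $(0,1)$. So the Hopkins--Morel spectral sequence \cite[Section 8]{Ho} gives $\pi_{*,*}(\MGL/p)=(\LL/p)[\tau]$. Hence $\pi_{a,b}$ vanishes for odd $a$ on $\MGL/p$, and on $\MGL/(p,v_i)$ for $i\geq1$.

Multiplication by $v_i$ on the module $\MGL/v_i$ is zero on the bottom cell. So it factors through the top cell, by an element of $\pi_{a,b}(\MGL/v_i)$ with $a$ odd. For $i=0$, this group is zero, so $p$ acts as zero on $\MGL/p$. For $i\geq1$, this group is $p$-divisible, so multiplication by $v_i$ is $p$ times a module map. Thus $v_i$ acts as zero on $\MGL/p\wedge_{\MGL}\MGL/v_i$, and therefore on $P(l)$ for $l>i$.
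\end{proof}

\subsection{Lifting motivic homology classes}

\begin{proposition}\label{prop:lift}
Let $h,j\geq1$ and $d\leq p^h$. Then the map
\[ P(h)_{2d-j,d-j}(X)\to H_{2d-j,d-j}(X;\Z/m) \]
is surjective.
\end{proposition}

\begin{proof}
By (a), it suffices to lift from $P(l+1)$ to $P(l)$ for every $l\geq h$. The obstruction is an element, killed by $v_l$, of the group
\[ P(l)_{2d-j-2p^l+1,\ d-j-p^l+1}(X). \]
By (b), this group is zero unless $l=h$ and $d=p^h$. In that case, (a) and (b) identify it with $H_{1-j,1-j}(X;\Z/m)$. This is a higher Chow group of zero-cycles, hence a quotient of $\bigoplus_{x\in X(\C)}K^M_{j-1}(\C)/m$. It vanishes for $j\geq2$. For $j=1$, it is $CH_0(X)/m=\Z/m$, and it maps isomorphically to $\pi_{0,0}P(h)$. Multiplication by $v_h$ is injective on $\pi_{0,0}P(h)$, as one sees in the Betti realization. So the obstruction vanishes in all cases.
\end{proof}

\subsection{Lens spaces}
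Let $L_l$ be the complement of the zero section in the line bundle $\OO(m)$ over $\PP^{p^l}$. The inclusion of a fiber $\Gm$ gives a stable map $\iota\colon S^{1,1}\to(L_l)_+$. Its realization generates $H_1(L_l;\Z)=\Z/m$.

\begin{proposition}\label{prop:lens}
Suppose that $l=0$ or $m=p$. The map $\Sigma^{1,1}P(l)\to P(l)\wedge(L_l)_+$ induced by $\iota$ extends over $\Sigma^{1,1}P(l+1)$.
\end{proposition}

\begin{proof}
Put $r=p^l$ and $y=c_1(\OO(1))$. There is a Gysin triangle
\[ P(l)\wedge(L_l)_+\longrightarrow P(l)\wedge\PP^r_+\stackrel{\chi}{\longrightarrow}\Sigma^{2,1}P(l)\wedge\PP^r_+, \]
where $\chi$ is the cap product with $[m](y)$. Let $b_0,\dots,b_r$ be the basis of $\MGL_{*,*}(\PP^r)$ dual to the powers of $y$. Then $b_0$ is the class of a point, and the connecting map on the summand $b_0$ is $\pm\iota$.

If $l=0$, then $\chi(b_r)=mb_0$. If $m=p$, then $\chi(b_r)=\sum_{i<r}a_ib_{r-1-i}$. By Proposition~\ref{prop:zero}, in both cases the restriction of $\chi$ to the summand $b_r$ is a unit multiple of the composite
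\[ \Sigma^{2r,r}P(l)\stackrel{v_l}{\longrightarrow}\Sigma^{2,1}P(l)\stackrel{b_0}{\longrightarrow}\Sigma^{2,1}P(l)\wedge\PP^r_+. \]
We obtain a map from the fiber of $v_l$, which is $\Sigma^{1,1}P(l+1)$, to the fiber of $\chi$. It is compatible with the connecting maps, so a unit multiple of it is the required extension.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:range}}

\begin{proof}
Put $h=j$ in case (1) and $h=1$ in case (2), so that $d\leq p^h$. Let $\alpha\in H^{2c+j}(X;\Z/m)$ be supported on a closed subset $Z$ of codimension $\geq c$. By the Beilinson--Lichtenbaum theorem \cite{Voe}, the motivic complex $\Z/m(c+j)$ is the truncation in degrees $\leq c+j$ of the derived direct image of $\mu_m^{\otimes(c+j)}\cong\Z/m$ on the Zariski site. The cohomology sheaves $\mathcal H^b$ of this direct image satisfy $H^a_Z(X,\mathcal H^b)=0$ for $a<c$ by \cite{BlO}. Hence $\alpha$ lifts to
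\[ H^{2c+j,c+j}(X;\Z/m)\cong H_{2d-j,d-j}(X;\Z/m). \]
By Proposition~\ref{prop:lift}, it lifts further to an element $\tilde\alpha\in P(h)_{2d-j,d-j}(X)$.

Put $U=L_0\times\dots\times L_{h-1}\times\Gm^{j-h}$. Let $x_i\in H^1(U;\Z/m)$ be the class from the $i$-th factor that has value $1$ on the circle of that factor. Applying Proposition~\ref{prop:lens} successively, and using $S^{1,1}\to(\Gm)_+$ for the last $j-h$ factors, we get a map
\[ \psi\colon\Sigma^{j,j}P(h)\to P(0)\wedge U_+. \]
Its realization sends the bottom cell to the product of the $j$ circles. Compose this realization with the map to $\Sigma^jH\Z/m$ given by the Thom class and $x_1\cdots x_j$. The realization of $P(h)$ is connective with $\pi_0=\Z/m$, so the composite is determined by its value on the bottom cell. It is therefore the canonical map, up to sign.

Consequently, $\alpha$ is Poincar\'e dual to $\pm(\mathrm{pr}_X)_*(x_1\cdots x_j\cap[\gamma])$, where $\gamma=\psi(\tilde\alpha)\in P(0)_{2d,d}(X\times U)$. By (c), after multiplication by an integer congruent to $1$ modulo $m$, the class $\gamma$ lifts to $\MGL_{2d,d}(X\times U)$. Proposition~\ref{prop:push} completes the proof.
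\end{proof}

\section{Proof of Theorem~\ref{thm:ex}}\label{sec6}

In this section, cohomology has $\Z/p$ coefficients. We give a necessary condition for strong coniveau $\geq1$, show that it fails on an Eilenberg--MacLane space, and transfer the failure to a projective variety.

\subsection{A necessary condition for strong coniveau $\geq1$}
The Milnor operation $Q_i$ is a derivation of degree $2p^i-1$ with $Q_i^2=0$. For a class $x$ of degree one, $Q_ix=(Q_0x)^{p^i}$. These operations commute with the Gysin maps of complex varieties, because they kill the universal complex Thom class for reasons of degree; see \cite[Proposition 3.2]{Ka} and \cite{Ya}. Put $\Phi=Q_3Q_4\cdots Q_{j+2}$.

\begin{proposition}\label{prop:obs}
If $\alpha\in\tilde N^1H^{j+2}(X)$, then $\Phi\alpha$ lies in the image of $Q_1$.
\end{proposition}

\begin{proof}
It suffices to show that $\Phi\beta$ lies in the image of $Q_1$ for every class $\beta$ of degree $j$ on a space. The class $z=Q_1\cdots Q_j\beta$ has even degree, and we claim that $\Phi\beta=z^{p^2}$ (compare Tamanoi \cite{Ta}). Both sides are Steenrod operations applied to $\beta$. By the calculations of Cartan and Serre, it is enough to check the identity when $\beta$ is a product of classes of degree one and of reductions of generators of $H^2(\C\mathrm{P}^\infty;\Z)$. If there are fewer than $j$ factors of degree one, both sides vanish. If $\beta=x_1\cdots x_j$, then $z=\pm\det((Q_0x_a)^{p^i})_{1\leq a,i\leq j}$, and the identity is clear. Finally, write $z=Q_1z'$. Then $z^{p^2}=Q_1(z'z^{p^2-1})$.
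\end{proof}

\subsection{The universal example}

\begin{proposition}\label{prop:EM}
Let $b$ be the fundamental class of $K(\Z/p,j+1)$. Then $\Phi Q_0b$ does not lie in the image of $Q_1$.
\end{proposition}

\begin{proof}
Pull back to $(B\Z/p)^{j+1}$ by $b\mapsto x_0x_1\cdots x_j$. The cohomology of this product has one monomial in each multidegree $(d_0,\dots,d_j)$. A Steenrod operation applied to $x_0\cdots x_j$ involves only multidegrees with all $d_i$ in the set $\mathcal D=\{1,2,2p,2p^2,\dots\}$. The class $\Phi Q_0(x_0\cdots x_j)$ contains the multidegree $(2,2p^3,\dots,2p^{j+2})$ with coefficient $\pm1$.

Suppose that $\Phi Q_0b=Q_1u$. Since $2p-1>2$, the pull-back of $u$ contains a monomial with $d_0=2$ and $d_i=2p^{i+2}-2p+1$ for some $i\geq1$. The class $u$ is a polynomial in Steenrod operations applied to $b$. As $d_0=2$, the monomial comes from a product of at most two such classes. So $d_i$ is a sum of at most two elements of $\mathcal D$. Since $d_i$ is odd and greater than $1$, we get $2p(p^{i+1}-1)\in\mathcal D$. This is impossible, because $p^{i+1}-1$ is greater than $1$ and prime to $p$.
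\end{proof}

\subsection{Proof of Theorem~\ref{thm:ex}}

\begin{proof}
Put $n=4p^{j+2}$. The degree $2+2(p^3+\dots+p^{j+2})$ of $\Phi Q_0b$ is less than $n$. Let $F$ be a finite $n$-skeleton of $K(\Z/p,j+1)$. Then Proposition~\ref{prop:EM} holds on $F$. By Proposition~\ref{prop:approx} for the constant presheaf $F$, the class $b$ is pulled back by a map $F\to U(\C)$ from a class $\beta$ on a connected smooth variety $U$. By \eqref{eq:root}, $\beta$ extends to a root stack $\mathcal U_M$.

We now use the Godeaux--Serre construction. Let $\mathcal L_1,\dots,\mathcal L_r$ be the tautological roots on $\mathcal U_M$. Let $\mathcal P\to\mathcal U_M$ be the projective bundle of $(\OO\oplus\mathcal L_1\oplus\dots\oplus\mathcal L_r)^{\oplus(n+1)}$. It has a section, and its coarse space is projective. A nontrivial element of a stabilizer acts on the fiber of this vector bundle with at least two eigenvalues, each of multiplicity $\geq n+1$. So the points of $\mathcal P$ with trivial stabilizer form a smooth variety $\mathcal P^\circ$, whose complement has codimension $>n$. A general $n$-dimensional linear section $X$ of the coarse space is therefore a smooth projective subvariety of $\mathcal P^\circ$. By the Lefschetz theorem \cite[II.1.2]{GM}, the pair $(\mathcal P^\circ,X)$ is $n$-connected. Hence the composite $F\to U\to\mathcal P^\circ$ is homotopic to a map into $X$.

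Put $\alpha=Q_0(\beta|_X)\in H^{j+2}(X)$. It is the reduction of a torsion integral class, so it has coniveau $\geq1$ by \cite[Proposition 2.8]{BO}. Its pull-back to $F$ is $Q_0b$, so $\Phi\alpha$ does not lie in the image of $Q_1$. By Proposition~\ref{prop:obs}, $\alpha\notin\tilde N^1H^{j+2}(X)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADF} A. Asok, B. Doran and J. Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017), no. 6, 1890--1925.

\bibitem{AHW} A. Asok, M. Hoyois and M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory II: principal bundles and homogeneous spaces}, Geom. Topol. \textbf{22} (2018), 1181--1225.

\bibitem{BO} O. Benoist and J. C. Ottem, \emph{Two coniveau filtrations}, Duke Math. J. \textbf{170} (2021), 2719--2753.

\bibitem{BlO} S. Bloch and A. Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 181--201.

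\bibitem{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem{CF} P. E. Conner and E. E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{De} F. D\'eglise, \emph{Bivariant theories in motivic stable homotopy}, Doc. Math. \textbf{23} (2018), 997--1076.

\bibitem{Ga} O. Gabber, \emph{Affine analog of the proper base change theorem}, Israel J. Math. \textbf{87} (1994), 325--335.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{Ho} M. Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015), 173--226.

\bibitem{Jo} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, Algebraic $K$-theory I, Lecture Notes in Math. 341, Springer, 1973, 293--316.

\bibitem{Ka} M. Kameko, \emph{Coniveau filtrations with $\Z/2$ coefficients}, arXiv:2504.19388.

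\bibitem{Le} M. Levine, \emph{Comparison of cobordism theories}, J. Algebra \textbf{322} (2009), 3291--3317.

\bibitem{Mo} F. Morel, \emph{The stable $\A^1$-connectivity theorems}, $K$-Theory \textbf{35} (2005), 1--68.

\bibitem{NSO} N. Naumann, M. Spitzweck and P. A. \O stv\ae r, \emph{Motivic Landweber exactness}, Doc. Math. \textbf{14} (2009), 551--593.

\bibitem{Qu} D. Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem{Ta} H. Tamanoi, \emph{The image of the BP Thom map for Eilenberg--MacLane spaces}, Trans. Amer. Math. Soc. \textbf{349} (1997), 1209--1237.

\bibitem{Ti} Z. Tian, \emph{Local-global principle and integral Tate conjecture for certain varieties}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem{Voe} V. Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. (2) \textbf{174} (2011), 401--438.

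\bibitem{Vo} C. Voisin, \emph{On the coniveau of rationally connected threefolds}, Geom. Topol. \textbf{26} (2022), 2731--2772.

\bibitem{Ya} N. Yagita, \emph{Coniveau filtrations and Milnor operation $Q_n$}, Math. Proc. Cambridge Philos. Soc. \textbf{175} (2023), 521--538.

\end{thebibliography}
\end{document}
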